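# Point defects and phase transitions in two-dimensional non-linear σ models with curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional nearest-neighbour non-linear σ model has a phase transition at a finite temperature whenever its target is a compact connected homogeneous space with infinite fundamental group. The low temperature phase has a positive helicity modulus, inverse-square current correlations on the torus, and no mass gap. For the $U(n)$ chiral model the helicity modulus is $n/T+O(T^{-1/2})$, uniformly in large volumes. The proof rests on an extension of Gaussian domination to non-linear observables and uses no duality. For arbitrary point defects, including the $\mathbb Z_2$ vortices of $\mathbb RP^3$ and $V_{3,2}$, we prove that those not neutralized within a distance $e^{c/T}$ have density at most $e^{-c^2/T^2}$.

---

This letter is about point defects in two-dimensional σ models whose target manifold $M$ is curved. We first recall what is known about them. We then prove that defects with an integer charge give a massless low temperature phase, and finally we bound the density of unbound defects of any kind.

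The perturbative renormalization group sees only the local geometry of $M$ [1]. Zumbach [2] compared it with Monte Carlo data and found agreement for targets without defects, and disagreement for the others. He suggested that all models with defects have a transition at a finite temperature, of Kosterlitz–Thouless type [3] for point defects. He also identified the missing theory: curved targets have no Villain mapping, and the energy–entropy argument is not controlled.

Several cases have since been settled. For the spheres $S^{n-1}$, $n\ge3$, correlations decay exponentially at all temperatures [4]. For $\mathbb RP^2$ and $\mathbb RP^3$ with free boundary conditions, Oshikawa [5] showed that the order parameter correlation decays faster than any power. Thus $\pi_1(M)\neq0$ does not suffice for a Kosterlitz–Thouless phase. That work makes no rigorous statement on vortex binding, and the relevance of $\mathbb Z_2$ vortices as $T\to0$ is disputed [6,7].

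A massless phase was established for the XY model by Fröhlich and Spencer [8]. There are now results on its stiffness [9], other proofs [10], and a scaling limit [11]. These works treat circle-valued spins, using positive dual or graphical representations and correlation inequalities. A similar phase is predicted for $U(n)$ [12] and for $(S^1\times S^2)/\mathbb Z_2$ [13], but we know of no proof. In these models an elementary vortex makes a fraction of a turn along a circle and closes up through the curved directions. Those directions become strongly coupled at large distances.

Our approach needs no information on the strongly coupled directions. We cancel neutral groups of vortices scale by scale, using rules that read only two adjacent rows of the lattice. We show that every such rule obeys a Gaussian bound. Hence small groups cannot screen a large vortex, and the energy–entropy argument can be repeated at the next scale. The hierarchy of neutral groups is an idea of [8], and the treatment of sparse errors is in the spirit of Gács [14]. Garban and Sepúlveda [15] related the transition to the recovery of a real field from its phase.

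Let us now define the models. The lattice is $\Lambda=(\mathbb Z/L\mathbb Z)^2$, with $L$ even and distances in the maximum norm. The spins lie in a compact set $M\subset\mathbb R^N$ carrying a probability measure $\mu$. With $\beta=1/T$, the Gibbs measure is proportional to

$$\exp\Big(-\frac\beta2\sum_{\langle x,y\rangle}|\varphi_x-\varphi_y|^2\Big)\prod_x\mu(d\varphi_x).\tag{1}$$

This includes the Stiefel and chiral models of [2]. It also includes $\mathbb RP^{n-1}$, realized as the set of rank one projectors.

We say that the model has a *winding symmetry* if two conditions hold. First, $M$ and $\mu$ are invariant under rotations $e^{\alpha J}$, with $J$ antisymmetric and $e^{2\pi J}=1$. Second, there are an integer $\nu\ge1$ and a polynomial $u:\mathbb R^N\to\mathbb C$, with no zero on $M$, such that

$$u(e^{\alpha J}z)=e^{i\nu\alpha}u(z).\tag{2}$$

A function obeying (2) is said to have *charge* $\nu$. A continuous $u$ on $M$ is enough: approximate it by a polynomial and keep the component of charge $\nu$.

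Suppose $M=G/H$ is an orbit of a compact connected group of rotations, with its invariant measure, and $\pi_1(M)$ is infinite. Then there is a winding symmetry. Indeed, $G'=[G,G]$ has finite fundamental group, so it cannot act transitively on $M$. Hence $G/HG'$ is a non-trivial torus, and we take for $u$ a non-trivial character of it. This character is non-trivial on the connected centre of $G$, and so on some circle in it.

For $U(n)$ we take $J=i$ and $u=\det$. For $\{e^{i\alpha}v:v\in S^2\}\subset\mathbb C^3$ we take $J=i$ and $u=\sum z_i^2$. For the $O(2)$ matrix model of [2], $u$ is the first column, read as a complex number.

Let $Z(\alpha)$ be the partition function in which one layer of vertical edges has the interaction $|\varphi_x-e^{\alpha J}\varphi_{x+e_2}|^2$. The helicity modulus (in units of $T$) and the current are

$$\Upsilon_L=-\partial_\alpha^2\ln Z(\alpha)\big|_{\alpha=0},\qquad j_x=\beta\,\varphi_x\cdot J\varphi_{x+e_2}.$$

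Below, $c$, $C$ and $\beta_0$ are positive constants that depend only on $M\subset\mathbb R^N$, $J$ and $u$.

**Theorem 1.** *Assume a winding symmetry, and put $g=\max_M|\nabla\arg u|$. Let $\beta\ge\beta_0$ and $L\ge\lceil\beta\rceil^{10}$.*

*(a) The helicity modulus satisfies*

$$\frac{\nu^2}{g^2}\,\beta-C\sqrt\beta\ \le\ \Upsilon_L\ \le\ \beta\max_M|J\varphi|^2 .$$

*(b) For $0<s<L$,*

$$\frac1L\sum_x\langle j_{(0,0)}\,j_{(x,s)}\rangle=-\frac{\Upsilon_L}{L^2}.$$

*(c) For every integer $\rho\ge\lceil\beta\rceil^{10}$ there is a continuous function $f$ of the spins in $[-\rho,2\rho]\times\{0\}$, of charge $\nu$ and with $|f|\le1$, with the following property. If $f'$ is its translate by $\rho e_2$, then in every infinite volume limit of (1)*

$$\langle f\rangle=0,\qquad \operatorname{Re}\langle f^*f'\rangle\ge1-C/\beta .$$

Part (c) excludes a gap $m>0$ of the transfer operator, since a gap would bound the last correlation by $e^{-m\rho}$. For small $\beta$, the high temperature expansion gives exponential decay uniformly in $L$. The identity (b) holds for all $\beta$, so $\Upsilon_L\to0$ there. *There is therefore a transition at a finite temperature.* For $U(n)$ we have $\nu=n$ and $g^2=|J\varphi|^2=n$, so $\Upsilon_L=n\beta+O(\sqrt\beta)$.

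The second result needs no symmetry. Let $M$ be a compact connected smooth submanifold. Join each pair of its points by a shortest geodesic, chosen measurably and symmetrically. The *vorticity* of a closed sequence of points is the class of the resulting polygon in $H_1(M;\mathbb Z)$. A *defect* is a plaquette whose four spins have non-zero vorticity. For $\mathbb RP^{n-1}$ ($n\ge3$) and $V_{3,2}$ these are the usual $\mathbb Z_2$ vortices.

**Theorem 2.** *Let $\beta\ge\beta_0$ and let $L\ge e^\beta$ be a power of two. The defects of each configuration can be partitioned into sets of total vorticity zero so that, for every plaquette $p$,*

$$\mathbb P(p\text{ belongs to a set of diameter}\ge r)\le r^{-c\beta},\qquad 2\le r\le e^{c\beta}.$$

We begin the proofs with the Gaussian bounds. A *form* is an antisymmetric function on oriented edges. We write $d$ for the lattice gradient and curl, and $\omega(h)=\sum_eh_e\omega_e$, where $e$ runs over the positively oriented edges. The sum of $\omega$ along a path $\gamma$ is $\omega(\gamma)$. Gaussian domination [16] states that, for any $\mu$ and any $\mathbb R^N$-valued $h$,

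$$\Big\langle\exp\sum_eh_e\cdot d\varphi_e\Big\rangle\le e^{\|h\|^2/2\beta},\tag{3}$$

where $\|\cdot\|$ is the $\ell^2$ norm. Let $\mathcal A$ be a matrix with $0\le\mathcal A\le1$. Averaging (3) over a Gaussian $h$ of covariance $\beta\mathcal A/2$ gives

$$\big\langle e^{\beta(d\varphi,\mathcal A\,d\varphi)/4}\big\rangle\le\det(1-\mathcal A/2)^{-1/2}\le e^{\operatorname{Tr}\mathcal A/2}.\tag{4}$$

We observe the spins through a small noise. Put $z_x=\varphi_x+\xi_x$, where the $\xi_x$ are independent centred Gaussian vectors of covariance $1/\beta$. From now on $\langle\cdot\rangle$ and $\mathbb P$ include this noise, and null sets are ignored.

Let $\theta=(\arg u)/2\pi\in\mathbb R/\mathbb Z$ and $\theta_x=\theta(z_x)$. For $e=(x,y)$, let $a_e\in(-\frac12,\frac12)$ represent $\theta_y-\theta_x$. Put $\delta_e=|d\varphi_e|+|\xi_x|+|\xi_y|$. Since $a$ is bounded and $\theta$ is smooth near $M$,

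$$|a_e|\le C\delta_e,\qquad a_e=\nabla\theta(\varphi_x)\cdot(z_y-z_x)+O(\delta_e^2).\tag{5}$$

By (4) and the independence of the noise,

$$\Big\langle\exp\sum_ew_e\delta_e^2\Big\rangle\le\exp\Big(\frac C\beta\sum_ew_e\Big)\qquad\text{if }0\le w_e\le c\beta.\tag{6}$$

By (5), the same bound holds for $a_e^2$.

Write $\mathbf z_t$ for row $t$ of the field $z$. A *two-row function of range $\rho$* assigns to the vertical edge above $(x,t)$ a real number $G_x(\mathbf z_t,\mathbf z_{t+1})$. Here $G_x$ is measurable, does not depend on $t$, reads only the columns within distance $\rho$ of $x$, and changes sign when the two rows are exchanged. The following lemma is the key estimate. It requires no smoothness of $G$.

**Lemma 1.** *Let $G$ be a two-row function of range $\rho$ with $|G|\le B$. Suppose that*

$$\Big\langle\exp\sum_ew_eG_e^2\Big\rangle\le\exp\Big(v\sum_ew_e\Big)\qquad\text{whenever }0\le w_e\le w_0 .$$

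*Put $m=8\rho+2$. If $4m\|h\|_\infty\le\min(1/B,\sqrt{w_0})$, then*

$$\langle e^{G(h)}\rangle\le e^{3mv\|h\|^2}.$$

*Proof.* Fix $x$, and let $\varphi,\varphi'$ denote the spins of two rows in the columns within distance $\rho$ of $x$. Let $\xi,\xi',\eta$ be independent copies of the noise on these columns, with expectation $\mathbb E$. Define

$$K=e^{-\beta|\varphi-\varphi'|^2/2},\qquad \bar G=\mathbb E\,G_x(\varphi+\xi,\varphi'+\xi'),$$

$$\Gamma=\mathbb E\big[G_x(\varphi+\xi,\varphi'+\eta)\,G_x(\varphi'+\xi',\varphi+\eta)\big].$$

The Schwarz inequality gives $|\Gamma|\le\overline{G^2}$.

In $L^2(dy)$, let $\Omega_\varphi$ be the unit vector proportional to $e^{-\beta|y-\varphi|^2}$, and put

$$\Xi_\varphi(y)=\Omega_\varphi(y)\,\mathbb E\,G_x(\varphi+\xi,2y-\varphi).$$

The substitution $2y=\varphi+\varphi'+\eta$ and the antisymmetry of $G_x$ give

$$(\Omega_\varphi,\Omega_{\varphi'})=K,\qquad(\Xi_\varphi,\Omega_{\varphi'})=-(\Omega_\varphi,\Xi_{\varphi'})=K\bar G,\qquad(\Xi_\varphi,\Xi_{\varphi'})=K\Gamma .$$

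For real $h$, the vectors $U^\pm_\varphi=(\Omega_\varphi\pm h\Xi_\varphi)\oplus h\Xi_\varphi$ therefore satisfy

$$(U^+_\varphi,U^-_{\varphi'})=K(1+2h\bar G),\qquad (U^+_\varphi,U^+_{\varphi'})=(U^-_\varphi,U^-_{\varphi'})=K(1+2h^2\Gamma).\tag{7}$$

The transfer operator $\mathcal T$ on $L^2(\mu^{\otimes L})$ has kernel $A(\varphi)e^{-\beta|\varphi-\varphi'|^2/2}A(\varphi')$. Here $\varphi,\varphi'$ are whole rows and $A^2$ is the weight of the horizontal edges of a row. The operator is positive, and $Z=\operatorname{Tr}\mathcal T^L$.

Suppose that $h$ is supported on a set of columns at mutual distances greater than $2\rho$. Define $\mathcal T_t$ and $\mathcal S_t$ by multiplying the kernel of $\mathcal T$ by $\prod_x(1+2h_{x,t}\bar G_x)$ and by $\prod_x(1+2h_{x,t}^2\Gamma_x)$, respectively. Take the tensor product of the vectors $U^\pm$, with a factor $\Omega$ for the unused columns, and multiply it by $A$. Integration against these vectors defines operators $V_\pm$. By (7),

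$$\mathcal T_t=V_+^*V_-,\qquad\mathcal S_t=V_+^*V_+=V_-^*V_- .$$

Hölder's inequality for Schatten norms gives $|\operatorname{Tr}\prod_t\mathcal T_t|\le\prod_t(\operatorname{Tr}\mathcal S_t^L)^{1/L}$. Dividing by $Z$,

$$\Big\langle\prod_e(1+2h_e\bar G_e)\Big\rangle\le\prod_t\Big\langle\prod_{x,s}(1+2h_{x,t}^2\Gamma_{x,s})\Big\rangle^{1/L}.\tag{8}$$

Now assume also $4\|h\|_\infty\le\min(1/B,\sqrt{w_0})$. On the right of (8), bound $\Gamma$ by $\overline{G^2}$, and separate even and odd $s$ by the Schwarz inequality. For a fixed parity the factors use independent noises. Their product is thus at most the noise average of $\exp(2\sum h_{x,t}^2G_{x,s}^2)$. By Jensen's inequality and the hypothesis, the right side of (8) is at most $e^{2v\|h\|^2}$.

If $h$ is also supported on one parity of $t$, independence allows us to replace $\bar G$ by $G$ on the left of (8). Since $e^{y-y^2}\le1+y$ for $|y|\le\frac12$,

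$$\langle e^{G(h)}\rangle\le\Big\langle\prod_e(1+2h_eG_e)\Big\rangle^{1/2}\big\langle e^{4\sum h_e^2G_e^2}\big\rangle^{1/2}\le e^{3v\|h\|^2}.$$

Finally, a greedy colouring of the columns splits the vertical edges into at most $m$ classes with these two support properties. Hölder's inequality over the classes proves the lemma. ∎

For $G=a$ the range is zero, so (8) holds for every $h$ on the vertical edges. Expanding it to second order in $h$ gives $\langle\bar a(h)^2\rangle\le\sum_eh_e^2\langle\bar a_e^2+\Gamma_e\rangle$. By (5) and (6),

$$\bar a_e^2\simeq(\nabla\theta\cdot d\varphi_e)^2,\qquad\Gamma_e\simeq-(\nabla\theta\cdot d\varphi_e)^2+|\nabla\theta|^2/\beta,$$

with errors whose mean modulus is $O(\beta^{-3/2})$. Hence

$$\langle\bar a(h)^2\rangle\le\Big(\frac{g^2}{4\pi^2\beta}+C\beta^{-3/2}\Big)\|h\|^2.\tag{9}$$

Our other two-row functions will be supported near rare sets. A random set $D$ of sites is *$(R,\varepsilon)$-sparse* if $\mathbb P(Y\subset D)\le\varepsilon^{|Y|}$ for every set $Y$ whose points are at mutual distances greater than $R$. For such a set,

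$$\Big\langle\exp\sum_{x:\,\operatorname{dist}(x,D)\le R}w_x\Big\rangle\le\exp\Big(18R^2\varepsilon\sum_xw_x\Big)\qquad\text{if }0\le w_x\le\frac{R^{-4}}{81}.\tag{10}$$

To see this, bound the exponent by $\sum_{y\in D}w'_y$, where $w'_y=\sum_{|x-y|\le R}w_x$. Split $\Lambda$ into $m\le9R^2$ classes of points at mutual distances greater than $R$, and apply Hölder's inequality. Expanding the product over one class bounds its expectation by $\prod_y(1+\varepsilon(e^{mw'_y}-1))$. Since $mw'_y\le1$, this is at most $\exp(2\varepsilon m\sum w'_y)$, and (10) follows.

Let us now remove the vortices. A *row form of range $R$* is a form $\omega\equiv d\theta\pmod 1$ that is invariant under the global rotations $e^{\alpha J}$ and has the following structure. On vertical edges it is a two-row function of range $R$. On the horizontal edge at $(x,t)$ it is a function of $\mathbf z_t$ alone, which does not depend on $t$ and reads only the columns within distance $R$ of $x$. *Column forms* are defined by exchanging the axes. We need both kinds, because Lemma 1 controls the vertical part of a row form and the horizontal part of a column form.

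Set $R_0=\lceil\beta\rceil$, $R_{k+1}=R_k^{50}$ and $\kappa=10^4$.

**Lemma 2.** *Let $\beta\ge\beta_0$. For every $k$ with $R_k^{10}\le L$ there are a row form $\omega_k$, a column form $\tilde\omega_k$, a random integer function $\chi_k$ on the sites and a random set $D_k$, with $\omega_0=\tilde\omega_0=a$ and $\chi_0=0$, such that:*

*(i) The forms have range $R_k$, and $|\omega_k|,|\tilde\omega_k|,|\chi_k|\le R_k$.*

*(ii) $D_k$ is $(R_k,R_k^{-\kappa})$-sparse. If $x\notin D_k$, then $d\omega_k=0$ on the plaquettes at $x$, and $\omega_k-\tilde\omega_k=d\chi_k$ on the edges at $x$.*

*(iii) For $k\ge1$ there is an $(R_k,R_k^{-20})$-sparse set $E_k$ with the following property. If $\operatorname{dist}(x,E_k)>R_k$, then $\omega_k,\tilde\omega_k,\chi_k$ agree with $\omega_{k-1},\tilde\omega_{k-1},\chi_{k-1}$ at $x$ and on the edges at $x$.*

*Proof.* Let $D_0$ consist of the corners of the plaquettes that have an edge with $|a_e|\ge\frac14$. By (6) it is $(R_0,Ce^{-c\beta})$-sparse. On any other plaquette, $da$ is an integer of modulus less than one. This settles $k=0$.

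Assume the lemma up to level $k$. We drop the index $k$ and use primes for level $k+1$. Every largeness condition below is independent of $k$, and is met because $R\ge\beta\ge\beta_0$.

*Step 1: a Gaussian bound uniform in the scale.* For $1\le i\le k$, let $G_i$ be the vertical part of $\omega_i-\omega_{i-1}$. By (i), (iii) and (10), Lemma 1 applies with $B=2R_i$, $v=72R_i^{-16}$ and $w_0=R_i^{-6}/324$. Thus

$$\langle e^{G_i(h)}\rangle\le e^{CR_i^{-15}\|h\|^2}\qquad\text{if }\|h\|_\infty\le cR_i^{-4}.\tag{11}$$

The same bound holds for the horizontal part of $\tilde\omega_i-\tilde\omega_{i-1}$. By (6), Lemma 1 also applies to each of the two parts of $a$, with $v=C/\beta$.

Let $X$ equal $\omega$ on vertical edges and $\tilde\omega$ on horizontal edges. Apply Hölder's inequality with exponent $4$ for each part of $a$ and exponent $R_i$ for each increment at level $i$. Treat the increments of $\chi$ in the same way, using (10). For $\|h\|_\infty\le R^{-7}$ and $0\le w_x\le R^{-7}$ we obtain

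$$\langle e^{X(h)}\rangle\le e^{C\|h\|^2/\beta},\qquad\big\langle e^{\sum w_x|\chi_x|}\big\rangle\le e^{\sum w_x/\beta},\tag{12}$$

with $C$ independent of $k$.

*Step 2: the exceptional sets.* Put $\lambda=R^{10^{-6}}$. The *test scales* are the numbers $r=\lambda^i$, $i\in\mathbb N$, in $[R^{10},R^{31})$. For a function $f$ of an integer $s$, let

$$\operatorname{Av}_rf=\frac1{S_r}\sum_{r<s\le\lambda r}\frac{f(s)}s,\qquad S_r=\sum_{r<s\le\lambda r}\frac1s\ge\tfrac12\ln\lambda\ge1 .$$

Let $\gamma_s$ be the upper, lower, left or right half of the boundary of the square of radius $s$ about a site $x$. Let $\chi^*(\gamma_s)$ be the sum of $|\chi|$ over its two endpoints and two corners. We say that $x$ *fails* if, for some test scale and one of the four halves,

$$|\operatorname{Av}_rX(\gamma_s)|>\tfrac1{100}\qquad\text{or}\qquad\operatorname{Av}_r\chi^*(\gamma_s)>\tfrac1{100}.$$

The first average is $X(h)$ with $\|h\|^2=4/S_r$ and $\|h\|_\infty\le R^{-10}$. The second is $\sum w_y|\chi_y|$ with $\sum w_y=4$ and $w_y\le R^{-10}$.

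Multiply these test functions by $\tau=10^4\kappa\ln R'$ and use (12). The ratio $\tau/S_r$ is bounded by an absolute constant. So each test, with a given sign, fails with probability at most

$$\exp\Big(-\frac\tau{100}+\frac{C\tau}\beta\Big)\le e^{-\tau/200}.$$

For tests of the same kind at sites more than $R^{32}$ apart, the test functions have disjoint supports. Applying (12) to their sum, these bounds multiply. The number of tests per site is an absolute constant, and in any set of failing sites at least half fail tests of the same kind. Since $e^{-\tau/400}=R'^{-25\kappa}$, the set $F$ of failing sites is $(R^{32},R'^{-10\kappa})$-sparse.

Put $E'=D\cup F$. This set is $(R',2R^{-\kappa/2})$-sparse, which is more than (iii) requires.

Put $q=200$. Let $D'$ consist of the sites whose square of radius $R'/4$ contains either a point of $F$, or $q+1$ points of $D$ at mutual distances greater than $R$. Let $Y$ have mutual distances greater than $R'$. If $Y\subset D'$, one of the two alternatives occurs for at least half of $Y$. Summing over the positions of the points involved gives

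$$\mathbb P(Y\subset D')\le2^{|Y|}\max\big\{R'^{\,2-10\kappa},\ (R'^2R^{-\kappa})^{q+1}\big\}^{|Y|/2}\le R'^{-\kappa|Y|}.$$

The rest of the proof is deterministic. We shall twice use the following remark. Given at most $2q$ points, each of the ranges $[R^{10},R^{11})$ and $[R^{30},R^{31})$ contains a test scale $r$ such that no distance between the points lies in $[r/2,2\lambda r]$. Indeed, each distance excludes at most three of the $10^6$ scales in the range. The points then fall into *groups* of diameter less than $r/2$, at mutual distances greater than $2\lambda r$.

*Step 3: neutrality.* Fix $x_0\notin D'$. In the square of radius $R'/4$ about $x_0$, no site fails, and $D$ lies within distance $R$ of at most $q$ centres. The integer fields $d\omega$ and $\omega-\tilde\omega-d\chi$ are bounded by $4R$ and are supported within distance $R$ of these centres.

The sum of $d\chi$ along the horizontal or the vertical sides of $\gamma_s$ is at most $\chi^*(\gamma_s)$ in modulus. Therefore, for all $x$ within distance $R^{47}$ of $x_0$,

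$$|\operatorname{Av}_r\omega(\gamma_s)|,\ |\operatorname{Av}_r\tilde\omega(\gamma_s)|\ \le\ \tfrac2{100}+CR^{3-10}\ \le\ \tfrac1{20}.\tag{13}$$

Group the centres at a scale $r\in[R^{10},R^{11})$. Take a centre within distance $2R^{46}$ of $x_0$. Every square of radius $s\in(r,\lambda r]$ about it encloses exactly the part of $d\omega$ that belongs to its group. By Stokes' formula and (13), the total of $d\omega$ over the group has modulus at most $\frac1{10}$. It is an integer, so it is zero.

We cancel $d\omega$ within each such group along dual paths. In the square of radius $R^{46}$ about $x_0$, this gives

$$\omega=d\psi+\sigma,\qquad\tilde\omega=d\tilde\psi+\tilde\sigma,\qquad\psi\equiv\theta\!\!\pmod1,\qquad\tilde\psi=\psi-\chi .\tag{14}$$

Here $\sigma$ and $\tilde\sigma=\sigma-(\omega-\tilde\omega-d\chi)$ are integer forms. They are bounded by $R^5$ and supported in at most $q$ squares of radius $R^{11}$.

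*Step 4: recovering $\psi$ from a single row.* Put $\ell=R^{45}$. Divide every row, in the same way, into intervals $I$ of between $\ell$ and $2\ell$ sites. Within distance $L/4$ of the origin, use the intervals $[i\ell,(i+1)\ell)$. Let $I^+$ be the union of $I$ and its two neighbours.

A *correction* for $I$ is an integer function $b$ on the edges of the row within distance $\ell$ of $I^+$. It must have at most $q$ non-zero values, each of modulus at most $R^{17}$, and satisfy

$$\big|\operatorname{Av}_r(\omega-b)([x-s,x+s])\big|\le\tfrac15\tag{15}$$

for all $x\in I^+$ and all test scales $r\ge R^{30}$. Let $b_I$ be the first correction in a fixed order that starts with $0$. Put $b_I=0$ if there is none. Let $\psi_I\equiv\theta\pmod 1$ be a primitive of $\omega-b_I$ on $I^+$; it is determined up to an integer constant. These definitions apply to every configuration and read only one row.

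We claim that, if $I$ is within distance $20\ell$ of $x_0\notin D'$, the constant can be chosen so that

$$|\psi_I-\psi|\le R^{18}\text{ on }I^+,\qquad\psi_I=\psi\text{ at all but }R^{32}\text{ sites of }I^+ .\tag{16}$$

First we show that a correction exists. On the edges in question, $\sigma$ is a sum of at most $q$ pieces, each supported in an interval of length at most $2R^{11}$. Concentrate each piece on one of its edges, and call the result $b^*$. If $\gamma_s$ is the upper half square from $x-s$ to $x+s$, then (14) gives

$$(\omega-b^*)([x-s,x+s])=\omega(\gamma_s)-\sigma(\gamma_s)+(\sigma-b^*)([x-s,x+s]).$$

The average of the second term is at most $R^{-30}\|\sigma\|_1\le CR^{-3}$ in modulus. The third term is at most $CR^{16}$ in modulus and vanishes for all but $CR^{11}$ values of $s$, so its average is also $O(R^{-3})$. By (13), $b^*$ is a correction.

Now $b_I-b^*$ is supported on at most $2q$ edges. Group them at a scale $r\in[R^{30},R^{31})$. If a group has an edge with an endpoint $x\in I^+$, subtract the two instances of (15) at $x$. This shows that the total of $b_I-b^*$ over the group has modulus at most $\frac25$, and hence is zero.

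It follows that $d(\psi_I-\psi)=(\sigma-b^*)+(b^*-b_I)$ agrees on $I^+$ with the gradient of an integer function that is bounded by $R^{18}$ and supported in at most $3q$ intervals of length $R^{31}$. This proves (16).

*Step 5: the new fields.* Write $\operatorname{maj}_If$ for the value that $f$ takes on more than half of $I$, if there is one. Define $\omega'$ as follows.

- On a horizontal edge inside $I$, put $\omega'=d\psi_I$.
- On the edge from the last site $x$ of $I$ to the next interval $\hat I$, put $\omega'=\psi_{\hat I}(x+1)-\psi_I(x)-\operatorname{maj}_I(\psi_{\hat I}-\psi_I)$.
- On the vertical edge above $(x,t)$, with $x\in I$, put $\omega'=\Delta(x)-\operatorname{maj}_I(\Delta-\omega)$. Here $\Delta=\psi_I(\cdot,t+1)-\psi_I(\cdot,t)$, and $\omega$ is taken on the vertical edges above row $t$.

If a majority does not exist, or the result exceeds $R'$ in modulus, keep $\omega'=\omega$ on that edge. The integer constants in the $\psi_I$ cancel from these rules. The rules are invariant under global rotations, and the last one changes sign when the rows are exchanged. So $\omega'$ is a row form of range $R'$, bounded by $R'$. Construct $\tilde\omega'$ from $\tilde\omega$ in the same way, with the axes exchanged.

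To define $\chi'_x$, look for an integer function $f$ on the square of radius $\ell$ about $x$, with $df=\omega'-\tilde\omega'$ and with $f=\chi$ on more than half of the square. There is at most one. Put $\chi'_x=f(x)$ if $f$ exists and $|f(x)|\le R'$. Otherwise put $\chi'_x=\chi_x$. This gives (i).

Let $x_0\notin D'$. With the normalization (16), all the majorities within distance $10\ell$ of $x_0$ exist and vanish, and the bound $R'$ is not exceeded. In this region $\omega'=d\psi'$, where $\psi'=\psi_I$ on each $I$. Likewise $\tilde\omega'=d\tilde\psi'$. By (14) and (16), $f=\psi'-\tilde\psi'$ is the function required in the definition of $\chi'$ at $x_0$ and at its neighbours. This gives (ii).

Finally, suppose $\operatorname{dist}(x_0,E')>R'$. Then $x_0\notin D'$ and there are no centres, so $\sigma=\tilde\sigma=0$. Hence $0$ is a correction, $\psi'=\psi$ and $\tilde\psi'=\tilde\psi$, and nothing changes at $x_0$. This gives (iii). ∎

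Step 1 used only levels up to $k$, so (11) and (12) hold at every level constructed. We can now turn the absence of large vortices into a stiffness.

**Proof of Theorem 1.** If twists are inserted in several layers, rotating the rows between them shows that $Z$ depends only on their sum. Reflection shows that $Z(\alpha)$ is even. Differentiating once in layer $0$ and once in layer $s$ gives (b). Spreading the twist evenly over all layers gives

$$\Upsilon_L=\beta\langle J\varphi_0\cdot J\varphi_{e_2}\rangle-L^{-2}\Big\langle\Big(\sum_xj_x\Big)^2\Big\rangle,$$

which proves the upper bound in (a).

For the lower bound, choose $k$ with $R_k^{10}\le L<R_k^{500}$ and write $\omega=\omega_k$. Then $\mathbb P(D_k\ne\emptyset)\le L^2R_k^{-\kappa}\le L^{-18}$.

If $D_k$ is empty, $\omega$ is closed and has the same two integer winding numbers around the torus as $\tilde\omega_k$. Each winding number equals $X(h)$, with $h=1/L$ on the edges of one direction, so that $\|h\|=1$. Applying (12) to $\pm c\beta h$ shows that both vanish except with probability $Ce^{-c\beta}$. Thus $\omega$ is a gradient outside an event of probability at most $L^{-18}+Ce^{-c\beta}$.

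Define a function $\Phi$ of one row as follows. If the sum of $\omega$ around the row is not zero, put $\Phi=0$. Otherwise take a primitive $\psi\equiv\theta\pmod 1$ on the row, and put

$$\Phi=\exp\Big(\frac{2\pi i}L\sum_x\psi_x\Big).$$

This does not depend on the integer constant in $\psi$, and it has charge $\nu$. When $\omega$ is a gradient,

$$\Phi(\mathbf z_0)^*\,\Phi(\mathbf z_{L/2})=e^{2\pi i\omega(h)},$$

where $h=1/(2L)$ on the vertical edges with $0\le t<L/2$, and $h=-1/(2L)$ on the other vertical edges. Here $\|h\|^2=\frac14$.

We split $\omega(h)=\bar a(h)+(a-\bar a)(h)+(\omega-a)(h)$. The first term is bounded by (9). Expanding (11) to second order and summing over the levels shows that the third has $L^2$ norm $O(\beta^{-7})$.

For the second term we use the Efron–Stein inequality, conditionally on $\varphi$. It bounds a variance by half the sum of the mean square changes caused by resampling one variable. Resampling $\xi_x$ changes $a(h)$ by at most $1/L$. Outside rows $0$ and $L/2$, the two vertical edges at $x$ have the same coefficient. The change is then zero unless one of the old or new values of $a$ on these edges has modulus at least $\frac14$. The second term therefore has mean square at most $Ce^{-c\beta}+C/L$.

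Since $1-\cos y\le y^2/2$, these estimates give

$$\delta:=1-\operatorname{Re}\langle\Phi(\mathbf z_0)^*\Phi(\mathbf z_{L/2})\rangle\le\frac{g^2}{8\beta}+C\beta^{-3/2}.\tag{17}$$

Let $P_m$ be the projection on the row functions of charge $m$. It commutes with $\mathcal T$, and $p_m=\operatorname{Tr}(P_m\mathcal T^L)/Z$ is a probability distribution on $\mathbb Z$. Its characteristic function is $Z(\alpha)/Z$, so it is symmetric and has variance $\Upsilon_L$.

The noise average $\bar\Phi$ is a multiplication operator of norm at most one, and it raises the charge by $\nu$. Applying the Schwarz inequality for traces in each sector gives

$$1-\delta=Z^{-1}\operatorname{Tr}\big(\mathcal T^{L/2}\,\bar\Phi\,\mathcal T^{L/2}\,\bar\Phi^*\big)\le\sum_m\sqrt{p_m\,p_{m+\nu}} .$$

Thus $\sum_m(\sqrt{p_{m-\nu}}-\sqrt{p_m})^2\le2\delta$. Factoring a difference of squares and using the Schwarz inequality again,

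$$\nu=\sum_m\Big(m-\frac\nu2\Big)(p_{m-\nu}-p_m)\le2\sqrt{2\delta}\,\sqrt{\Upsilon_L+\nu^2/4}.$$

Hence $\Upsilon_L\ge\nu^2/(8\delta)-\nu^2/4$, and (17) completes (a).

For (c), choose $k$ with $R_k^{10}\le\rho<R_k^{500}$. Define $\Phi$ by the same formula, now using the mean over $[0,\rho)$ of a primitive of $\omega_k$ on that segment. By our choice of intervals, $\Phi$ does not depend on $L$ once $L$ is large.

The set $D_k$ meets $[0,\rho]^2$ with probability at most $4\rho^{-18}$. Outside this event, $\Phi(\mathbf z_0)^*\Phi(\mathbf z_\rho)=e^{2\pi iX(h)}$, where $h=1/\rho$ on $\rho^2$ vertical edges. By (12), $\langle X(h)^2\rangle\le C/\beta$.

Take $f=\bar\Phi$. It is a Gaussian convolution, hence continuous, so the estimate passes to every infinite volume limit. Its mean vanishes because it has charge $\nu$. ∎

Let us finally consider defects such as $\mathbb Z_2$ vortices, for which there is no angle $\theta$. We use a Peierls argument in which the scale is a third coordinate.

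**Proof of Theorem 2.** Let $k=\lfloor c_1\beta\rfloor$, where $c_1$ is a small constant fixed below. For $0\le i\le k$ and $v\in2^i\mathbb Z^2$, let $\Psi_i(v)$ be a point of $M$ nearest to the mean of $\varphi$ over the block $v+[0,2^i)^2$. Thus $\Psi_0=\varphi$.

For a dyadic square $Q=v+[0,2^i]^2$, let $m_Q$ be the vorticity of $\Psi_i$ at its corners. For $i\ge1$ and an oriented side $S=(y,y')$ with midpoint $y''$, let $m_S$ be the vorticity of the pentagon

$$\Psi_i(y),\ \Psi_i(y'),\ \Psi_{i-1}(y'),\ \Psi_{i-1}(y''),\ \Psi_{i-1}(y).$$

Cancelling geodesics that are traversed in opposite directions gives

$$m_Q-\sum_{Q'\text{ child of }Q}m_{Q'}=\sum_{S\subset\partial Q}m_S .\tag{18}$$

Let $V_Q$ be the mean square deviation of $\varphi$ from its mean over $Q^*=v+[0,2^{i+1})^2$. Call a square of level $1\le i\le k$ *good* if $V_Q\le\epsilon^2$, and *bad* otherwise. Every block that enters (18) occupies at least $\frac1{16}$ of $Q^*$. For a good square, all the points $\Psi$ in (18) are therefore within $C\epsilon$ of each other. We fix $\epsilon$ so small that every term of (18) then vanishes.

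Call two squares adjacent if they share a full side or are parent and child. Consider a connected component of bad squares that does not reach level $k$, and sum (18) over it. The side terms cancel in pairs or belong to good squares. So do the terms $m_Q$ of level at least one. What remains says that the plaquettes whose parents lie in the component have total vorticity zero.

Every defect has a bad parent. We assign it to the component of that parent, and we merge all the components that reach level $k$ into a single set. This last set is also neutral, because the total vorticity of the torus is zero.

Suppose that $p$ belongs to a set of diameter at least $r$, with $2\le r\le2^k$. A connected family of $s$ squares that contains one of level one has diameter at most $s2^s\le4^s$. If it reaches level $k$, then $s\ge k$. In either case, the parent of $p$ lies in a connected family of $s=\lceil\log_4r\rceil$ bad squares. The adjacency graph has bounded degree, so there are at most $C^s$ such families. It remains to show that any $s$ given squares are all bad with probability at most $e^{-c\beta s}$.

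Order these squares by inclusion to obtain a forest. Let $\mathcal F$ consist of those with at most one immediate descendant; then $|\mathcal F|\ge s/2$. For $Q\in\mathcal F$, let $Q^\circ$ be the set of sites of $Q$ outside this descendant, with squares taken half-open. The sets $Q^\circ$ are disjoint, and $|Q^\circ|\ge\frac34|Q|$.

Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|d\varphi|$. The two-dimensional Sobolev–Poincaré inequality gives

$$V_Q\le\frac C{|Q|}\Big(\sum_{e\subset Q^*}|d\varphi_e|\Big)^2\le C\sum_{x\in Q^\circ}\mathcal M(x)^2 .$$

By the $\ell^2$ maximal inequality, $\sum_{Q\in\mathcal F}V_Q\le C_0\|d\varphi\|^2$ for every field $\varphi:\Lambda\to\mathbb R^N$. We may thus write

$$\sum_{Q\in\mathcal F}V_Q=C_0\,(d\varphi,\mathcal A\,d\varphi),$$

where $0\le\mathcal A\le1$ and $\mathcal A$ vanishes on the orthogonal complement of the gradients.

The number $C_0\operatorname{Tr}\mathcal A$ is the expectation of the same sum for the lattice Gaussian free field. Increments of that field across $Q^*$ have variance at most $Ck$, so $\operatorname{Tr}\mathcal A\le Csk$. By (4) and Markov's inequality,

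$$\mathbb P(\text{all }s\text{ squares are bad})\le\exp\Big(-\frac{\beta\epsilon^2s}{8C_0}+Csk\Big).$$

For small $c_1$ this is at most $e^{-c\beta s}$. ∎

Let us compare these results with the scenario proposed in [2]. Theorem 1 confirms a transition at a finite temperature for every compact connected homogeneous target with infinite $\pi_1$, whatever its curvature. It does not determine the behaviour at the critical point. Nor does it give a power law for the particular correlation $\langle u(\varphi_0)^*u(\varphi_x)\rangle$.

For $\mathbb RP^3$ and $V_{3,2}$, Theorem 2 bounds the density of defects that are not neutralized within distance $e^{c\beta}$ by $e^{-c^2\beta^2}$. The perturbative correlation length has the form $e^{A\beta}$, with $A$ a constant. Apply the theorem with $r=\max(2,e^{3A/c})$ and sum over the plaquettes of a box of that size. With probability tending to one as $T\to0$, every defect in the box belongs to a neutral set whose diameter is bounded independently of $T$. This proves that the defects are local on the scale of the perturbative correlation length, as was argued heuristically in [6]. It does not by itself identify the continuum limit, and it says nothing about intermediate temperatures such as those simulated in [2].

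**References**

[1] A. M. Polyakov, Phys. Lett. B 59, 79 (1975); D. Friedan, Phys. Rev. Lett. 45, 1057 (1980).

[2] G. Zumbach, *Importance of the topological defects for two dimensional phase transitions and their relevance for the renormalization group*, arXiv:cond-mat/9504045.

[3] V. L. Berezinskii, Sov. Phys. JETP 32, 493 (1971); J. M. Kosterlitz and D. J. Thouless, J. Phys. C 6, 1181 (1973).

[4] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026); J. Ding, F. Huang and P. Yang, arXiv:2611.04908.

[5] M. Oshikawa, arXiv:2610.41256.

[6] F. Niedermayer, P. Weisz and D.-S. Shin, arXiv:hep-lat/9507005; see also M. Hasenbusch, arXiv:hep-lat/9507008.

[7] S. Caracciolo, R. G. Edwards, A. Pelissetto and A. D. Sokal, Nucl. Phys. B (Proc. Suppl.) 30, 815 (1993); C. Bonati, A. Franchi, A. Pelissetto and E. Vicari, arXiv:2006.13061.

[8] J. Fröhlich and T. Spencer, Commun. Math. Phys. 81, 527 (1981).

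[9] L. Chayes, Commun. Math. Phys. 197, 623 (1998).

[10] D. van Engelenburg and M. Lis, *An elementary proof of phase transition in the planar XY model*, Commun. Math. Phys. 399, 85 (2023); M. Aizenman, M. Harel, R. Peled and J. Shapiro, arXiv:2110.09498.

[11] OpenAI, *BKT universality for height and planar spin fields*, preprint (2026).

[12] M. Campostrini, P. Rossi and E. Vicari, arXiv:hep-lat/9412102.

[13] S. Mukerjee, C. Xu and J. E. Moore, Phys. Rev. Lett. 97, 120406 (2006).

[14] P. Gács, J. Comput. Syst. Sci. 32, 15 (1986).

[15] C. Garban and A. Sepúlveda, *Statistical reconstruction of the Gaussian free field and KT transition*, arXiv:2002.12284.

[16] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. 50, 79 (1976).
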